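\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CP}{\C\textup{P}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\mmu}{\bar\mu}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Closed characteristics via Adams operations]
{On closed characteristics of star-shaped hypersurfaces via Adams operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

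\begin{abstract}
We consider non-degenerate star-shaped hypersurfaces of $\R^{2n}$ with finitely
many closed characteristics. We prove that such a hypersurface is dynamically
convex, unless two closed characteristics of opposite index parity have the same
ratio of mean index to period. In particular, if the reciprocals of the periods
are rationally independent, there are exactly $n$ closed characteristics, as the
contact Hofer-Zehnder conjecture predicts. The proof uses Adams operations on the
equivariant $K$-theory of sublevel sets and an estimate of Tate on $p$-adic
cyclotomic fields.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma\subset\C^n$, $n\geq2$, be a smooth compact hypersurface which meets
each ray from the origin once and transversally, and let $H:\C^n\to\R$ be the
positively $2$-homogeneous function equal to $1$ on $\Sigma$. On $\Sigma$, the
flow of $\dot z=i\nabla H(z)$ is the Reeb flow of the Liouville form, and its
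periodic orbits are called closed characteristics. Such an orbit $x$ has a period
$a(x)$, a Conley-Zehnder index $\mu(x)$ and a mean index $\mmu(x)$. One says that
$\Sigma$ is \emph{non-degenerate} if $1$ is not an eigenvalue of the linearized
return map of any closed characteristic, prime or iterated. It is then
\emph{dynamically convex} if all the indices are at least $n+1$. The basic example
is the ellipsoid
\[
  \partial E(a_1,\dotsc,a_n):=\Big\{\textstyle\sum_j\pi|z_j|^2/a_j=1\Big\}
\]
with irrational ratios $a_i/a_j$, which has exactly $n$ prime closed
characteristics.

Hofer-Zehnder \cite[p.~263]{HZ} conjectured that a Hamiltonian diffeomorphism of
$\CP^d$ has either $d+1$ or infinitely many periodic points. Ginzburg-G\"urel
\cite{GG} obtained infinitely many periodic points from one locally maximal fixed
point with homologically visible iterates, and Shelukhin \cite{She} proved the
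homological form of the conjecture. Allais \cite{All1,All2} recovered both results
from the sublevel sets of generating functions of $S^1$-invariant
$2$-homogeneous Hamiltonians of $\C^{d+1}$. For positive autonomous Hamiltonians
without this invariance, the corresponding statement is the
\emph{$n$-or-$\infty$ conjecture} (see \cite{CGG1}): $\Sigma$ has either exactly
$n$ or infinitely many prime closed characteristics.

This is a theorem for $n=2$ \cite{CGHHL}. In higher dimensions, most of what is
known requires dynamical convexity. Under this hypothesis there are at least $n$
prime orbits, by a theorem of \c{C}ineli-Ginzburg-G\"urel \cite{CGG1} which
extends the work of Long-Zhu \cite{LZ}. If moreover $\Sigma$ is non-degenerate and
their number is finite, this number is at most $2n-3$ \cite{CGG3}, and it is $n$
when $\Sigma=-\Sigma$ \cite{CGG1}. A general non-degenerate $\Sigma$ has two prime
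orbits by Hu-Long \cite{HL}. The lower bound $n$ has been obtained by forbidding
certain values of the index, see Duan-Liu-Long-Wang \cite{DLLW}, or by bounding the
mean indices from below, see Fan-Zhao \cite{FZ}. An upper bound was found by
G\"urel \cite{Gur} for flows whose Floer differential vanishes.

In this article we derive dynamical convexity from finiteness. Let us call
$c(x):=\mmu(x)/a(x)$ the \emph{slope} of $x$. Two prime closed characteristics
form a \emph{resonant pair} if they have the same slope and indices of opposite
parity.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a non-degenerate star-shaped hypersurface with finitely many prime
closed characteristics. If $\Sigma$ has no resonant pair, then it is dynamically
convex.
\end{thm}

The converse holds by \cite[Theorem~A]{CGG1}. The hypothesis does not forbid any
value of the indices or of the mean indices. The results quoted above now give the
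following count.

\begin{cor}\label{cor:count}
Under the hypotheses of Theorem~\ref{thm:main}, the number $r$ of prime closed
characteristics satisfies $n\leq r\leq\max(n,2n-3)$, and $r=n$ if
$\Sigma=-\Sigma$.
\end{cor}

A resonant pair forces a rational relation between the reciprocals of the periods.
We thus obtain the $n$-or-$\infty$ conjecture, for non-degenerate hypersurfaces,
under a hypothesis on the periods alone.

\begin{cor}\label{cor:indep}
Let $\Sigma$ be a non-degenerate star-shaped hypersurface with finitely many prime
closed characteristics, of periods $a_1,\dotsc,a_r$. If $1/a_1,\dotsc,1/a_r$ are
linearly independent over $\Q$, then $r=n$, and the linearized return maps are
conjugate to those of $\partial E(a_1,\dotsc,a_n)$.
\end{cor}

We do not prove the whole conjecture: we neither treat degenerate hypersurfaces
nor exclude resonant pairs. The obstacle in the resonant case is pointed out at
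the end of the paper.

Let $m_j$ be the number of good closed characteristics of index $j$, iterates
included (see Section~\ref{se:mas}). The Morse inequalities give $m_{n+1}\geq1$.
The main step of the proof is the stronger inequality
\[
  m_{n+1}>m_{n-1}.
\]
It concerns orbits of small action, whereas our hypothesis controls the homology
of the sublevel sets $X(t)$ of the action only for large $t$. Now $X(t)$ is the
fixed locus of a cyclic group acting on $X(p^Nt)$. Smith theory compares the
homologies of these two spaces, but it forgets the degrees. We recover them from
the Adams operations, in the way that Tate \cite{Tat} and Sen \cite{Sen} recover
the weights of a $p$-adic Galois representation. The inequality produces an
elliptic orbit with an iterate whose rotation angles are all small and positive.
We then show that this iterate makes the homology of $X(t)$ nearly periodic in
$t$, hence one-dimensional.

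Several other ingredients are borrowed. The variational setting is Viterbo's
convexification \cite{Vit} of the Clarke dual action, used like the conical
generating functions of Givental \cite{Giv} and Allais \cite{All1}. Our product is
the analogue of the composition of \cite{All2}. The use of the Smith inequality at
a time of maximal dimension comes from \cite{CGG1}, following \cite{She}; see also
\cite{CGG2}. The near periodicity is modelled on the recurrence of
pseudo-rotations in \cite{GG}. In Floer homotopy theory, the fixed loci of cyclic
groups were studied by Rezchikov \cite{Rez} and equivariant $K$-theory by
C\^ot\'e-Kartal \cite{CK}.

\subsection*{Organization of the paper}
Section~\ref{se:mas} recalls the iteration theory of the index and
Section~\ref{se:dual} sets up the variational principle. Section~\ref{se:join}
defines the product. Section~\ref{se:iter} describes the homology of the sublevel
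sets at large times. Theorem~\ref{thm:main} and its corollaries are proved in
Section~\ref{se:proof}, except for the inequality $m_{n+1}>m_{n-1}$, which is
the subject of Section~\ref{se:adams}.

\section{Maslov index}\label{se:mas}

From now on, $\Sigma$ is non-degenerate and has finitely many prime closed
characteristics $x_1,\dotsc,x_r$, of periods $a_1\leq\dotsb\leq a_r$. We set
$\Sp:=\bigcup_ia_i\Z$. We allow negative iterates: for $x$ prime and
$k\in\Z\setminus0$, the orbit $x^k$ has \emph{action} $ka(x)$, slope $c(x)$, and
$\mu(x^{-k})=-\mu(x^k)$. If $x$ has $2q$ Floquet multipliers on the unit circle,
there are irrational numbers $\theta_1,\dotsc,\theta_q\in(0,1)$, its
\emph{angles}, such that
\begin{equation}\label{eq:iter}
  \mu(x^k)=k\mmu(x)+\sum_{j=1}^q\big(1-2\{k\theta_j\}\big),\qquad k\in\Z\setminus0,
\end{equation}
where $\{\cdot\}$ is the fractional part; see \cite{Lon}. The orbit $x^k$ is
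\emph{good} if $\mu(x^k)\equiv\mu(x)\bmod2$. Odd iterates are good. Even iterates
are either all good or all bad, and in the second case $x$ is \emph{alternating}.
We set $\epsilon_i:=1/2$ if $x_i$ is alternating and $\epsilon_i:=1$ otherwise. An
elliptic orbit, that is one with $q=n-1$, is not alternating.

We need the following simple case of the common index jump theorem of \cite{LZ}.

\begin{lem}\label{lem:rec}
For all $l_0\geq1$ and $\eta>0$, there exist $T_0>1/\eta$, even integers $k_i$ and
an integer $d_c$ for each slope $c$, such that $|k_ia_i-T_0|<\eta$,
$|d_c-cT_0|<\eta$ and
\[
  \mu(x_i^{k_i+l})=d_{c(x_i)}+\mu(x_i^l),\qquad 1\leq l\leq l_0.
\]
\end{lem}

\begin{proof}
By Dirichlet's lemma, there is a large $T_0$ such that each $T_0/a_i$ is very close
to an even integer $k_i$, and $T_0\theta/a_i$ is very close to an integer for each
angle $\theta$ of $x_i$. By \eqref{eq:iter}, the integer
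$\mu(x_i^{k_i+l})-\mu(x_i^l)$ is then very close to $k_i\mmu(x_i)$, hence to
$c(x_i)T_0$.
\end{proof}

\section{The dual action functional}\label{se:dual}

The material of this section is classical; see \cite{EH,Vit,LLW,AK}.

\subsection{A variational principle}
Fix $\rho_0>0$ such that the Hessian of $P_\rho(z):=\pi|z|^2+\rho H(z)$ lies
between $\pi$ and $3\pi$ for $|\rho|\leq\rho_0$. The Legendre transform
$P_\rho^*$ is $2$-homogeneous, of class $C^{1,1}$ and smooth away from $0$, where
$\partial_\rho P_\rho^*<0$.

A \emph{speed} of length $w\geq1$ is a $w$-tuple $\rho$ of elements of
$(-\rho_0,\rho_0)$, seen as a step function on $\R/w\Z$. Its \emph{time} is the sum
of its entries. We set
\[
\begin{gathered}
  E_w:=\Big\{y\in L^2(\R/w\Z,\C^n)\ \Big|\ \int_0^we^{2i\pi s}y(s)\,\ud s=0\Big\},\\
  F_\rho(y):=\int_0^wP^*_{\rho(s)}(y(s))\,\ud s-\mathcal{A}(y),
\end{gathered}
\]
where $\mathcal A(y)$ is the symplectic area of the closed curve
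$s\mapsto\int_0^se^{2i\pi\sigma}y(\sigma)\,\ud\sigma$. If $y=\sum_{j\neq-w}y_j$
with $y_j\in e^{2i\pi js/w}\C^n$, then
\begin{equation}\label{eq:fourier}
  \mathcal A(y)=\sum_j\frac{\|y_j\|^2}{4\pi(1+j/w)},\qquad\text{while}\quad
  P_0^*(y)=\frac{|y|^2}{4\pi}.
\end{equation}
The relation $y=\nabla P_\rho(z)$ identifies the critical points of $F_\rho$ with
the $w$-periodic solutions of $\dot z=i\rho(s)\nabla H(z)$. They have value $0$.
If the time $t$ of $\rho$ is not in $\Sp$, the origin is the only critical point.
If $t\in\Sp\setminus0$, each orbit $x^k$ of action $t$ gives a cone over a circle
of critical points, of nullity $2$ and Morse index
\begin{equation}\label{eq:index}
  \ind=\mu(x^k)-n-1+2nw.
\end{equation}
Indeed, after multiplication of loops by $e^{2i\pi s}$, $F_\rho$ is the Clarke dual
action of the convex Hamiltonian $P_{\rho(s)}(e^{-2i\pi s}\,\cdot)$. The
linearized flow of this Hamiltonian has lower Conley-Zehnder index
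$\mu(x^k)-1+2nw$, and the dual Morse index is this number minus $n$.

Let $E'\subset E_w$ be the finite dimensional space of modes $-w<j\leq2w$ and let
$E''$ be its orthogonal complement. By \eqref{eq:fourier}, $F_\rho$ is uniformly
convex along $E''$. The reduced function
\[
  f_\rho(y'):=\min_{y''\in E''}F_\rho(y'+y''),\qquad y'\in E',
\]
is $2$-homogeneous and $C^1$ in $(\rho,y')$. The set $N(\rho):=\{F_\rho<0\}$
retracts by deformation on the set of minimizers over $\{f_\rho<0\}$. A non-zero
critical point of $F_\rho$ is bounded away from $0$, so $F_\rho$ is smooth near it
for the $L^\infty$ topology. The Euler-Lagrange equation shows that the minimizer
depends continuously on $y'$ in $L^\infty$. By the implicit function theorem, the
minimizer and $f_\rho$ are therefore smooth near non-zero critical points. There
$f_\rho$ has the same index and nullity as $F_\rho$.

\subsection{Homology of sublevel sets}
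Let $X(\rho)$ be the mapping cone of $N(\rho)\hookrightarrow E_w$. If the time $t$
is not in $\Sp$, then $0$ is a regular value of $f_\rho$ on the unit sphere. Speeds
with given time and length form a convex set, so $X(\rho)$ depends only on $(t,w)$
up to canonical homotopy equivalence. We denote it by $X(t;w)$. With $\rho$
constant, it has the equivariant homotopy type of a finite complex for the
translation action of $S^1=\R/w\Z$. If $\rho$ is only invariant under the cyclic
subgroup $C_k$, the equivalence $X(\rho)\simeq X(t;w)$ is $C_k$-equivariant. By
construction,
\begin{equation}\label{eq:fixed}
  X(kt;kw)^{C_k}=X(t;w).
\end{equation}

Let $\F$ be a field of characteristic different from $2$. For $t\notin\Sp$ and $w$
large, we set
\[
  G_*(t):=\widetilde H_{*+2nw}(X(t;w);\F).
\]
Lemma~\ref{lem:unit} will justify the omission of $w$. Since $F_\rho$ decreases
with $\rho$, there are \emph{continuation maps} $G(t)\to G(t')$ for $t\leq t'$.
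They are isomorphisms if $[t,t']\cap\Sp=\emptyset$. The circle action defines an
operator $B$ of degree $1$ on $G(t)$.

Let $t\in\Sp\setminus0$, and write $t^\pm$ for nearby times on either side. On the
unit sphere of $E'$, the time at which $f_\rho(y')$ vanishes is a function of $y'$
which is Morse-Bott along the critical circles. Hence, equivariantly,
\begin{equation}\label{eq:cells}
  X(t^+;w)/X(t^-;w)\simeq\bigvee_{ka(x)=t}S^1_+\wedge_{C_{|k|}}S^{W(x^k)},
\end{equation}
where $W(x^k)$ is the sum of $\R$ and the negative space of the Hessian. We call
these summands \emph{cells}. The group $C_{|k|}$ preserves the orientation of
$W(x^k)$ if and only if $x^k$ is good \cite{Vit,LLW}. So a bad cell has no homology
over $\F$. A good cell has two generators $\check x^k$ and $\hat x^k$, which
satisfy, in the grading of $G$,
\[
  \deg\check x^k=\mu(x^k)-n,\qquad\deg\hat x^k=\mu(x^k)-n+1,\qquad
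  B\check x^k=\pm k\hat x^k.
\]
Let $\partial$ be the connecting map from the homology of \eqref{eq:cells} to
$G(t^-)$. We say that $t$ is \emph{ascending} if $\ker\partial$ is the span of the
classes $\hat x^k$. In that case, each good orbit $x^k$ of action $t$ kills a class
of degree $\mu(x^k)-n-1$ and creates a class of degree $\mu(x^k)-n+1$.

\begin{lem}\label{lem:asc}
If $B=0$ on $G(t^\pm)$ and if $k\neq0$ in $\F$ for every good orbit $x^k$ of action
$t$, then $t$ is ascending.
\end{lem}

\begin{proof}
We have $k\,\partial\hat x^k=\pm B\partial\check x^k=0$. Conversely,
$\ker\partial$ is the image of $G(t^+)$, so it lies in $\ker B$, which is the span
of the $\hat x^k$.
\end{proof}

\section{Joins}\label{se:join}

Let $\rho^0,\dotsc,\rho^m$ be speeds of lengths $w_0,\dotsc,w_m$, and let $\rho$ be
obtained by inserting $\rho^1,\dotsc,\rho^m$ at some integer times of $\rho^0$. The
same operation on loops is a linear isometric embedding
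$I:\bigoplus_iE_{w_i}\to E_w$, with $w=\sum w_i$. The area is additive under
insertion of closed curves, so
\[
  F_\rho(I(y_0,\dotsc,y_m))=\sum_iF_{\rho^i}(y_i).
\]
Thus $I$ maps the join of the $N(\rho^i)$ to $N(\rho)$ and induces a map
$I:\bigwedge_iX(\rho^i)\to X(\rho)$. In particular, concatenation defines a product
\[
  G_i(t)\otimes G_j(t')\to G_{i+j}(t+t'),\qquad t,\ t',\ t+t'\notin\Sp,
\]
which is associative and commutes with continuation maps.

For $H_0=\kappa\pi|z|^2$ and constant $\rho$, formula \eqref{eq:fourier} shows that
$N(\rho)$ retracts on a sphere of dimension $2n(w+\lfloor\kappa t\rfloor)-1$. The
linear interpolation between $H_0$ and $H$ has no non-zero periodic solution of
small period. Hence, for $w=1$ and small $\varepsilon>0$, the space
$G(\varepsilon)$ is spanned by the class $e$, of degree $0$, of the sphere of
constant loops.

\begin{lem}\label{lem:unit}
For $t\notin\Sp$ and small $\varepsilon$, the map $\xi\mapsto\xi e$ is an
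isomorphism from $G(t)$, computed in length $w$, to $G(t+\varepsilon)$, computed in
length $w+1$.
\end{lem}

\begin{proof}
Consider the speed $(\rho,0)$. An element of $E_{w+1}$ can be uniquely written as
$y_0+\frac{v}{w}e^{-2i\pi s}$ on $[0,w]$ and $-ve^{-2i\pi s}+b+y_1$ on $[w,w+1]$,
where $y_0\in E_w$, $v,b\in\C^n$, and $y_1$ has no modes $0$ and $-1$. For $v=0$ the
functional is $F_\rho(y_0)+Q(y_1)$, with $Q$ positive definite by
\eqref{eq:fourier}. An integration by parts in the area shows that the only term
containing $b$ is $-\langle v,b\rangle/2\pi$. By Hadamard's lemma,
\[
  F_{(\rho,0)}=F_\rho(y_0)+Q(y_1)+\langle v,b'\rangle,\qquad
  b':=h(y_0,v,y_1)-b/2\pi,
\]
with $h$ continuous and $1$-homogeneous. We take $b'$ as a coordinate instead of
$b$. Then $\{F_{(\rho,0)}\leq0\}\setminus0$ is homotopy equivalent to the join of
$N(\rho)$ with the unit sphere of the negative space $\{v=-b'\}$ (compare
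\cite[Proposition~B.1]{Giv}). This space is deformed to $\{v=0\}$ through the
non-positive spaces $\{v=-sb'\}$, and the resulting join is the one that defines
multiplication by $e$.
\end{proof}

So $G(t)$ is spanned by a power of $e$ for $0<t<a_1$ and every length. We denote
this generator by $e$ as well.

\begin{cor}\label{cor:vanish}
There exists $t_0$, independent of $\F$, such that the continuation map
$G(t)\to G(t')$ is zero whenever $t'-t>t_0$.
\end{cor}

\begin{proof}
Choose $\kappa>0$ with $H_0\leq H$. For $t>0$, the sets $N(\rho)$ of $H_0$ are
contained in those of $H$. The class $e$ comes from $H_0$, where it dies at time
$t_0:=1/\kappa$. So the image of any $\xi\in G(t)$ in $G(t')$ is killed by
multiplication by $e$, and it vanishes by Lemma~\ref{lem:unit}.
\end{proof}

\begin{lem}\label{lem:local}
Let $x$ be a prime orbit and let $k_0,\dotsc,k_m$ be non-zero integers with sum
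$k\neq0$. Suppose that the corresponding iterates are good and that
$\deg\hat x^k=\sum_i\deg\hat x^{k_i}$. Let $\xi_i\in G(k_ia(x)^+)$ be classes whose
images in the homology of \eqref{eq:cells} are the $\hat x^{k_i}$. Then
$I_*(\xi_0\otimes\dotsb\otimes\xi_m)\neq0$ in $G(ka(x)^+)$, for every choice of
insertion times.
\end{lem}

\begin{proof}
Let $\rho^i$ be constant speeds of times exactly $k_ia(x)$. By Morse theory, $\xi_i$
is represented by a cycle in $\{F_{\rho^i}\leq0\}\setminus0$ which coincides with
the negative disk bundle near the critical circle of $x^{k_i}$. Let
$Z\subset\{F_\rho\leq0\}\setminus0$ be the image under $I$ of the join of these
cycles. Choose a parametrization of $x^{k_0}$, and let each inserted orbit start at
the point where it is inserted. This gives a critical point $y_*$ of $F_\rho$
associated with $x^k$. Near $y_*$, the cone $\R_+Z$ is a smooth submanifold of
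$L^\infty$. By \eqref{eq:index} and the hypothesis, its dimension is
\[
  \sum_i(\deg\hat x^{k_i}+2nw_i)=\ind(y_*)+2.
\]

Let $\Pi$ be the projection on $E'$ and let $E^+\subset E'$ be the positive space
of $\ud^2f_\rho(\Pi y_*)$, which has codimension $\ind(y_*)+2$. The Hessian of
$F_\rho$ is non-positive on $T_{y_*}(\R_+Z)$. It is positive definite on
$\Pi^{-1}(E^+)$, since $f_\rho\circ\Pi\leq F_\rho$ and $F_\rho$ is uniformly convex
along $E''$. So $\Pi$ maps $T_{y_*}(\R_+Z)$ isomorphically onto a complement of
$E^+$.

Let $\mathbb D\subset\Pi y_*+E^+$ be a small disk, on which $f_\rho>0$ except at the
center. If $y\in Z$ and $\Pi y\in\R_+\mathbb D$, then
$f_\rho(\Pi y)=F_\rho(y)=0$, so $y\in\R_+y_*$. Thus $\Pi Z$ meets $\R_+\mathbb D$
once and transversally. After a small increase of $\rho$, the cycle $\Pi Z$ lies in
$\{f_\rho<0\}$ and $\R_+\partial\mathbb D$ does not meet this set. The
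intersection number shows that $\Pi Z$ is not a boundary there.
\end{proof}

\section{Iteration properties}\label{se:iter}

By Corollary~\ref{cor:vanish}, for large $|t|$ the space $G(t)$ is a subquotient,
up to a shift of degree by $1$, of the homology of the cells with action in
$(t,t+t_0+1)$. So $\dim G(t)$ is bounded independently of $t$ and $\F$. By
\eqref{eq:iter}, there are constants $K,\delta,t_1>0$, independent of $\F$, with the
following property. For $|t|\geq t_1$,
\[
  G(t)=\bigoplus_{\text{slopes }c}G^c(t),
\]
where $G^c(t)$ is the part with degrees in $[ct-K,ct+K]$, and these intervals are at
mutual distance at least $\delta|t|\geq2$. We take $K$ large enough for the cells of
slope $c$ to affect only $G^c$. The Euler characteristic $\chi_c$ of $G^c(t)$ is
then constant on $t\geq t_1$ and on $t\leq-t_1$, and it does not depend on $\F$.

We recall some Smith theory \cite[Chapter~VII]{Bre}. Let $p$ be an odd prime, $u$
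the generator of $H^2(BC_p;\F_p)$ and $X$ a finite $S^1$-complex. The restriction
$H^*_{C_p}(X)\to H^*_{C_p}(X^{C_p})$ becomes an isomorphism when $u$ is inverted,
and $\dim H^*(X^{C_p})\leq\dim H^*(X)$. In case of equality the Borel spectral
sequence degenerates. Then $H^*_{C_p}(X)$ has no $u$-torsion and surjects on
$H^*(X)$, and $B=0$ since the second differential is dual to $uB$. By
\eqref{eq:fixed},
\begin{equation}\label{eq:smith}
  \dim G(t;\F_p)\leq\dim G(pt;\F_p).
\end{equation}
Let $D_\pm(p)$ be the maximum of $\dim G(t;\F_p)$ over $\pm t>0$.

\begin{lem}\label{lem:long}
For each odd prime $p$ and each sign, there is an interval $J\subset\{\pm t\geq
t_1\}$ of length $pa_1/(r+1)$ on which $\dim G(t;\F_p)=D_\pm(p)$ and whose points in
$\Sp$ are all ascending.
\end{lem}

\begin{proof}
The maximum is attained on some open interval $J_0$, hence on every $p^NJ_0$ by
\eqref{eq:smith}. So $B=0$ on $G(t)$ for $t\in p^NJ_0$, $N\geq1$. For $N$ large,
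this interval contains a subinterval $J$ of the required length which avoids
$p\Sp$. Lemma~\ref{lem:asc} applies there.
\end{proof}

\begin{lem}\label{lem:resonance}
Given a slope $c$ and a parity, let $A$ be the set of $i$ such that $x_i$ has this
slope and an index of this parity. Then $\sum_{i\in A}2\epsilon_i/a_i=cD$ for some
integer $D\geq0$. In particular all slopes are positive.
\end{lem}

\begin{proof}
Take $J$ as above, with $t>0$, and consider the part of $G^c(t;\F_p)$ whose degrees
have the parity of the $\hat x_i$, $i\in A$. Along $J$ its dimension $D$ is
constant. The sum of its degrees is $Dct+O(1)$, and it increases by $2$ for each
good iterate of an $x_i$, $i\in A$. Hence
$\sum_A2\epsilon_i/a_i=cD+O(1/p)$. As $D$ is bounded, we conclude by letting
$p\to\infty$.
\end{proof}

\begin{prop}\label{prop:large}
Suppose that $\Sigma$ has no resonant pair. There are integers $D_\pm$ such that,
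for $\F=\Q$ and for $\F=\F_p$ with $p$ large enough:
\begin{enumerate}[(1)]
\item $\dim G(t)\leq D_\pm$ for $\pm t>0$, with equality for $\pm t\geq t_1$;
\item for $|t|\geq t_1$, each $G^c(t)$ is concentrated in degrees of one parity;
\item every $t\in\Sp$ with $|t|>t_1$ is ascending.
\end{enumerate}
\end{prop}

\begin{proof}
For a given slope $c$, all the classes $\hat x^k$ have the same parity, which we
call the right one. Take $p$ so large that the interval $J$ of
Lemma~\ref{lem:long} is longer than $t_0$. Along $J$, the continuation maps are
isomorphisms on the part of $G^c$ of the wrong parity. By
Corollary~\ref{cor:vanish}, this part vanishes. Hence
$D_\pm(p)=\sum_c|\chi_c|=:D_\pm$. For every $t$ with $\pm t\geq t_1$,
\[
  \sum_c|\chi_c|\leq\dim G(t;\Q)\leq\dim G(t;\F_p)\leq D_\pm.
\]
So equality holds and $G^c(t)$ is concentrated in the right parity. This gives (1)
and (2), and (3) follows from the long exact sequence.
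\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{se:proof}

\subsection{Preliminaries}
We assume that $\Sigma$ has no resonant pair. Since the slopes are positive, the
number $m_j$ of good orbits of index $j$ and positive action is finite. In
Section~\ref{se:adams} we will prove:

\begin{thm}\label{thm:ineq}
If $\Sigma$ has no resonant pair, then $m_{n+1}>m_{n-1}$.
\end{thm}

\begin{lem}\label{lem:definite}
For every $\eta>0$, there exist an elliptic prime orbit $x$ and an integer $m$ such
that $\{m\theta_j\}<\eta$ for all the angles of $x$, and $T:=ma(x)$ is larger than
$1/\eta$ and within $\eta$ of $a_i\Z$ for all $i$.
\end{lem}

\begin{proof}
Let $m_j^c$ count the orbits of slope $c$ among those counted by $m_j$. By
Theorem~\ref{thm:ineq}, $m^c_{n+1}>m^c_{n-1}$ for some $c$. Apply
Lemma~\ref{lem:rec} with a very small $\eta'$, and with $l_0$ such that
$l_0\mmu(x_i)>2n+2$ for all $i$. Set $d:=d_c$ and $t:=T_0+\eta'$.

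The space $G^c_d$ vanishes at very large times. By Proposition~\ref{prop:large}~(3),
$\dim G_d^c(t)$ is therefore the number of good orbits of slope $c$, action larger
than $t$ and index $d+n+1$, minus the corresponding number for the index $d+n-1$.
These orbits are among the $x_i^{k_i+l}$ with $1\leq l\leq l_0$. As $k_i$ is even,
we get
\[
  \dim G^c_d(t)=m^c_{n+1}-m^c_{n-1}>0.
\]
Since $d$ is large, $G_d^c$ vanishes at times close to $t_1$. So a class of degree
$d$ was created by some orbit $x^m$ of slope $c$, action $T<t$ and index $d+n-1$.
By \eqref{eq:iter},
\[
  0\leq(n-1-q)+2\sum_{j=1}^q\{m\theta_j\}=cT-d\leq(c+1)\eta'.
\]
Hence $q=n-1$, the $\{m\theta_j\}$ are $O(\eta')$, and $T=T_0+O(\eta')$.
\end{proof}

\subsection{Factorization of the unit}

\begin{prop}\label{prop:one}
We have $D_+\leq1$.
\end{prop}

\begin{proof}
Let $\varepsilon:=a_1/4$. Let $p>a_r/\varepsilon$ be a prime to which
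Proposition~\ref{prop:large} applies, and take $\F=\F_p$. Choose $x$, $m$ and $T$
as in Lemma~\ref{lem:definite}, with $\eta<\varepsilon$ so small that
$T>t_1+\varepsilon$ and $p\eta<\min(\theta,1-\theta)$ for all the angles $\theta$
of $x$. Since $x$ is elliptic, $\deg\hat x^k=k\mmu(x)-2\sum_j\{k\theta_j\}$. Hence
\begin{equation}\label{eq:additive}
  \deg\hat x^{1+pm}=\deg\hat x^{1-pm}+2p\deg\hat x^m.
\end{equation}
Let $s$ be slightly larger than $a(x)-pT$, and set $s':=s+2pT^+$. By
Proposition~\ref{prop:large}~(3), the classes $\hat x^{1-pm}$ and $\hat x^m$ lift to
$\beta\in G(s)$ and $\xi\in G(T^+)$.

Let $Y:=X(T^+;w)\wedge X(T^+;w)$, with $w$ large. Inserting two loops at each of
the times $w,2w,\dotsc,pw$ defines a $C_p$-equivariant map
\[
  I:X(s;pw)\wedge Y^{\wedge p}\to X(s';3pw).
\]
On the fixed loci, it induces the triple product
\begin{equation}\label{eq:triple}
  G(s/p)\otimes G(T^+)\otimes G(T^+)\to G(s'/p).
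\end{equation}
Let us show that this product is not zero. By Lemma~\ref{lem:local} and
\eqref{eq:additive}, some cohomology class $\alpha$ of $X(s';3pw)$ does not vanish
on $I_*(\beta\otimes\xi^{\otimes2p})$. By Proposition~\ref{prop:large}~(1), the
Smith inequality is an equality for both $X(s;pw)$ and $X(s';3pw)$. So $\alpha$ has
a $C_p$-equivariant extension $\tilde\alpha$. If \eqref{eq:triple} were zero, then
$I^*\tilde\alpha$ would vanish on the fixed locus and would be $u$-torsion. Let $y$
be a cellular cycle of $Y$ representing $\xi\otimes\xi$. The cycle $y^{\otimes p}$
is $C_p$-invariant, so the slant product $I^*\tilde\alpha/y^{\otimes p}$ is an
element of $\widetilde H^*_{C_p}(X(s;pw))$. It would be $u$-torsion, hence zero.
But its non-equivariant restriction does not vanish on $\beta$, a contradiction.

By associativity, there are thus $v\in G(s/p)$ and $\xi'\in G(T^+)$ with
$v\xi'\neq0$. This class lives at the time $\varepsilon':=s/p+T^+$, which is close
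to $a(x)/p$ and so lies in $(0,\varepsilon)$. After rescaling, $v\xi'=e$.
Multiplication by $e$ therefore factors as
\[
  G(T+\varepsilon)\xrightarrow{\ \cdot v\ }G(T+\varepsilon+s/p)
  \xrightarrow{\ \cdot\xi'\ }G(T+\varepsilon+\varepsilon').
\]
The interval $[T+\varepsilon,T+2\varepsilon]$ does not meet $\Sp$, so this
composition is an isomorphism by Lemma~\ref{lem:unit}. The middle space has
dimension $1$, because its time lies in $(0,a_1)$. The first one has dimension
$D_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\F=\Q$. For $t>0$, the space $G(t)$ has Euler characteristic $1$. It has
dimension $1$ by Propositions~\ref{prop:large} and~\ref{prop:one}. So $B=0$, and
every positive $t\in\Sp$ is ascending by Lemma~\ref{lem:asc}. Consequently the good
orbits have distinct actions and, ordered by action, their indices are
$n+1,n+3,n+5,\dotsc$ In particular $\mu(x)\geq n+1$ for every prime orbit $x$. By
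\eqref{eq:iter}, $\mu(x^{k+1})-\mu(x^k)\geq\mu(x)-q>0$, so the same bound holds for
all the positive iterates.
\end{proof}

\subsection{Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
A non-degenerate dynamically convex $\Sigma$ with finitely many prime orbits has
exactly $n$ non-alternating ones \cite[Theorem~A]{CGG1} and at most $\max(0,n-3)$
alternating ones \cite[Theorem~A]{CGG3}. It has no alternating one if
$\Sigma=-\Sigma$ \cite[Theorem~B]{CGG1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indep}]
If there were a resonant pair, Lemma~\ref{lem:resonance} would give two disjoint
non-empty sets $A$ and $A'$ such that $\sum_A\epsilon_i/a_i$ and
$\sum_{A'}\epsilon_i/a_i$ have a rational ratio. So the proof of
Theorem~\ref{thm:main} applies. The degree $d(t)$ of $G(t;\Q)$ is twice the number
of good orbits with action in $(0,t)$. With $c:=\sum_i2\epsilon_i/a_i$, this reads
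\[
  d(t)-ct=-2\sum_{\epsilon_i=1}\Big\{\frac t{a_i}\Big\}
  +\sum_{\epsilon_i=1/2}\Big(1-2\Big\{\frac t{2a_i}+\frac12\Big\}\Big).
\]
If $x^k$ is the last good orbit before $t$, then $d(t)=\mu(x^k)-n+1$. So all slopes
are equal to $c$, and $d(t)\leq ct$ by \eqref{eq:iter}. By Kronecker's theorem, the
supremum of $d(t)-ct$ is the number of alternating orbits, so there is none. Thus
\[
  \mu(x_1^k)-k\mmu(x_1)=n-1-2\sum_{i\geq2}\{ka_1/a_i\}.
\]
The average of the right hand side over $k\geq1$ is $n-r$, and that of the left
hand side is $0$ by \eqref{eq:iter}. Hence $r=n$.

Finally, for each $j$ the numbers $\pm\mmu(x_j)/\mmu(x_i)=\pm a_j/a_i$, $i\neq j$,
are distinct modulo $\Z$. Under this condition, \cite[Corollary~F]{CGG1} states that
the linearized flows of a non-degenerate dynamically convex hypersurface with $n$
prime orbits are conjugate to those of the corresponding ellipsoid.
\end{proof}

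\section{Adams operations and proof of Theorem~\ref{thm:ineq}}\label{se:adams}

Fix an odd prime $p$ and a positive integer $\ell$ which is a primitive root modulo
$p^2$. For $N\geq1$, let $k:=p^N$, let $\zeta$ be a primitive $k$-th root of unity,
and set $\KK:=\Q_p(\zeta)$ and $\OO:=\Z_p[\zeta]$. The automorphism
$\sigma:\zeta\mapsto\zeta^\ell$ generates the Galois group of $\KK/\Q_p$. It is
essential that the constants below do not depend on $N$.

\subsection{Weights of semilinear operators}
The normalized trace gives $\sigma$-invariant splittings $\OO=\Z_p\oplus\OO^0$ and
$\KK=\Q_p\oplus\KK^0$. We use the following estimate.

\begin{thm}[{Tate \cite[\S3.1, Proposition~7]{Tat}}]\label{thm:tate}
For each $j\in\Z$, the map $\sigma-\ell^j$ is invertible on $\KK^0$, and the norm of
its inverse is bounded independently of $N$.
\end{thm}

Tate proves this for $\sigma^{p-1}-\ell^{j(p-1)}$, on the kernel of the trace to
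$\Q_p(\zeta_p)$. This operator is a multiple of $\sigma-\ell^j$. On the fixed space
$\KK^0\cap\Q_p(\zeta_p)$, the eigenvalues of $\sigma$ are non-trivial roots of
unity. The statement above follows.

Fix an integer $D$ and a finite set $\mathcal J\subset\Z$. For $\nu$ large, the
disks $\ell^j+p^\nu\overline\Z_p$, $j\in\mathcal J$, are disjoint, and
Theorem~\ref{thm:tate} gives:
\begin{equation}\label{eq:tate}
\begin{gathered}
  \text{for $\lambda,\lambda'$ in these disks, $\lambda\sigma-\lambda'$ is
  invertible on $\KK^0\otimes\overline\Q_p$,}\\
  \text{with uniformly bounded inverse.}
\end{gathered}
\end{equation}
A \emph{$\gamma$-module} is a free $\OO$-module $\Lambda$ of rank at most $D$ with a
$\sigma$-semilinear bijection $\gamma$. Let $\Lambda^\flat$ be the largest invariant
$\Q_p$-subspace of $\Lambda[1/p]$ on which the eigenvalues of $\gamma$ lie in the
disks. We call $\Lambda$ \emph{admissible} if
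$\Lambda^\flat\otimes\KK\to\Lambda[1/p]$ is an isomorphism. Its \emph{weights} are
then the $j\in\mathcal J$, each counted as many times as $\gamma|_{\Lambda^\flat}$
has eigenvalues in the $j$-th disk.

By \eqref{eq:tate}, if the matrix of $\gamma$ in some $\KK$-basis has entries in
$\Q_p$ and eigenvalues in the disks, then this basis spans $\Lambda^\flat$ and
$\Lambda$ is admissible. The functor $\flat$ is exact. So if two terms of a short
exact sequence are admissible, then so is the third, and the weights add up.

\begin{lem}\label{lem:sen}
There exists $C$, independent of $N$, such that for every admissible $\Lambda$:
\begin{enumerate}[(1)]
\item if $j\in\mathcal J$ is not a weight, then $\gamma-\ell^j$ is invertible on
$\Lambda[1/p]$ and $(\gamma-\ell^j)^{-1}\Lambda\subset p^{-C}\Lambda$;
\item if $\gamma'$ is semilinear and $\gamma'\equiv\gamma\bmod p^C$, then
$(\Lambda,\gamma')$ is admissible with the same weights.
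\end{enumerate}
\end{lem}

\begin{proof}
We first show that $\Lambda$ coincides with $(\Lambda\cap\Lambda^\flat)\otimes\OO$
up to a bounded power of $p$. Let $E$ be a finite extension of $\Q_p$ containing all
the extensions of degree at most $D$. After extension of scalars to $\OO_E$, we may
assume that $\Lambda$ is an invariant $\OO\otimes\OO_E$-lattice in
$V\otimes_{\Q_p}\KK$. Here $V$ is an $E$-vector space and $\gamma=A\otimes\sigma$,
where $A$ is triangular with eigenvalues in the disks. We argue by induction on
$\dim V$.

If $\dim V=1$, then $\Lambda$ is a $\sigma$-invariant lattice in $\KK\otimes E$. Up
to a factor equal to the discriminant of $E$, the ring $\OO\otimes\OO_E$ is the
maximal order, and $\Lambda$ is a product of fractional ideals of the field factors
of $\KK\otimes E$. These factors are permuted transitively by $\sigma$, so the
ideals have the same valuation. This proves the claim.

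In general, let $V'\subset V$ be an invariant hyperplane and let $\lambda$ be the
eigenvalue on $V/V'$. Up to a bounded power of $p$, the image of $\Lambda$ in
$(V/V')\otimes\KK$ is generated by an element of $V/V'$. Lift this element to
$v=v_0+y\in\Lambda$, with $v_0\in V$ and $y\in V'\otimes\KK^0$. Then
$(\gamma-\lambda)v\in\Lambda\cap(V'\otimes\KK)$. By induction, its component
$(\gamma-\lambda)y$ is bounded with respect to $(\Lambda\cap V')\otimes\OO^0$. As
$A$ is triangular in some basis of $\Lambda\cap V'$, \eqref{eq:tate} shows that $y$
is bounded. So $v_0$ is bounded with respect to $\Lambda$, and the claim follows.

We may thus assume that $\Lambda=\OO^d$ and that $\gamma$ has a matrix
$A\in GL_d(\Z_p)$. On $(\KK^0)^d$, assertion (1) follows from \eqref{eq:tate} by
triangularization. On $\Q_p^d$, it follows from the lower bound on
$|\det(A-\ell^j)|$.

For (2) we follow Sen \cite{Sen}. Write the matrix of $\gamma'$ as $A+Y$, with
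$Y=Y^\flat+Y^0\in M_d(\Q_p)\oplus M_d(\KK^0)$ small. The operator
$Z\mapsto A\sigma(Z)-ZA$ on $M_d(\KK^0)$ is triangular over $\OO_E$, with diagonal
terms as in \eqref{eq:tate}. So we can solve $A\sigma(Z)-ZA=-Y^0$ with
$Z=O(|Y^0|)$. After the change of basis $1+Z$, the matrix becomes
\[
  (1+Z)^{-1}(A+Y)(1+\sigma Z)=A+Y^\flat+O(|Y||Y^0|).
\]
For $C$ large, the iteration of this step converges to a basis in which the matrix
$A'$ has entries in $\Z_p$ and $A'\equiv A\bmod p^{\nu D+1}$. The characteristic
polynomials of $A$ and $A'$ then have the same number of roots in each disk.
\end{proof}

Set $s:=C+2$. Let $V$ be a free $\OO/p^s$-module with a semilinear bijection. We
call $V$ admissible if some $\gamma$-module lifting it is admissible. By
Lemma~\ref{lem:sen}, all its lifts are then admissible with the same weights, which
we call the weights of $V$. An \emph{isogeny} is an equivariant map $V\to V'$
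between two such modules of the same rank whose cokernel is killed by $p$.

\begin{lem}\label{lem:isog}
If $V\to V'$ is an isogeny and $V$ is admissible, then $V'$ is admissible with the
same weights.
\end{lem}

\begin{proof}
Lift the isogeny to $f:\Lambda\to\Lambda'$. By Nakayama's lemma,
$p\Lambda'\subset f(\Lambda)$. Hence $f\gamma f^{-1}\equiv\gamma'\bmod p^{s-1}$ on
$\Lambda'$, and Lemma~\ref{lem:sen}~(2) applies to $(\Lambda',f\gamma f^{-1})$.
\end{proof}

There is no loss of precision in this statement, so it can be applied any number of
times.

\subsection{Equivariant $K$-theory of sublevel sets}
Let $\LL$ be the standard representation of $S^1$ and $z$ its class, and set
$R:=\Z_p[[z-1]]$. For a finite pointed $S^1$-complex $Y$, we write
\[
  K^*(Y):=\widetilde K^*_{S^1}(Y)\otimes_{\Z[z^{\pm1}]}R,\qquad
  M_U^*(Y):=K^*(Y\wedge S(U)_+).
\]
Here $U=\bigoplus_i\LL^{n_i}$, where the $n_i$ are powers of $p$, and $S(U)$ is its
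unit sphere. Ranks are counted over the two degrees $0$ and $1$. We use the
following standard facts \cite{Seg,AS,AR}.

The group $M_U^*(Y)$ is a module over $R/\lambda_U$, where
$\lambda_U:=\prod_i(1-z^{n_i})$. It fits in the Gysin sequence
\begin{equation}\label{eq:gysin}
  0\to K^i(Y)/\lambda_U\to M^i_U(Y)\to\ker\big(\lambda_U|K^{i+1}(Y)\big)\to0.
\end{equation}
For $U=\LL^k$ it is the $C_k$-equivariant $K$-theory of $Y$ tensored with $\Z_p$,
and for $U=\LL$ it is the ordinary one. The Adams operation $\psi^\ell$ acts on all
these groups, semilinearly over $z\mapsto z^\ell$, and it commutes with
coboundaries since $\ell$ is invertible. We map $R$ to $\OO$ by $z\mapsto\zeta$, and
$\psi^\ell$ gives the operators $\gamma$. By the localization theorem and the Chern
character,
\begin{equation}\label{eq:loc}
  M^i_{\LL^k}(Y)\otimes_R\KK\simeq\bigoplus_j\widetilde H^{2j+i}(Y^{C_k};\Q)\otimes\KK,
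\end{equation}
and $\gamma$ acts on the $j$-th summand by $\ell^j\otimes\sigma$. Finally, the rank
of $M_U^*(Y)$ over $\Z_p$ is the sum over $g\in S^1$ of the dimensions of
$\widetilde H^*_{S^1}(Y^g\wedge S(U^g)_+;\Q)$.

We now assume that $\Sigma$ has no resonant pair, and we fix the parameters in the
following order.
\begin{itemize}
\item Times $t_*\in(0,a_1)$ and $t^*>t_1$ outside $\Q\Sp$, such that $G_0(t^*)=0$
and all the orbits of index $n\pm1$ have action less than $t^*$.
\item A length $w_0>t^*/\rho_0$. We set $D:=D_+$ and
$\mathcal J:=\{0,\dotsc,\dim E'\}$, with $E'$ taken in length $w_0$.
\item A prime $p>t^*/a_1$ to which Proposition~\ref{prop:large} applies. This
determines $C$ and $s$.
\item An integer $N_0\geq1$ with $p^{N_0}t_*>\max(t_1,4/\delta)$, and finally a
large $N$.
\end{itemize}
For $\tau\in[kt_*,kt^*]$, we write $X_\tau:=X(\tau;kw_0)$. Let $U$ be the
representation such that $r_j:=\dim_\C U^{C_{p^j}}$ is equal to $p^{N-N_0-j}$ for
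$0\leq j\leq N-N_0$, and to $0$ for larger $j$. Then
$\lambda:=\lambda_U=\pm\prod_j\Phi_{p^j}^{r_j}$, where the $\Phi_{p^j}$ are the
cyclotomic polynomials. For $j<N$, the $p$-adic valuation of $\Phi_{p^j}(\zeta)$ is
at least $p^{j-N}$. Hence
\begin{equation}\label{eq:val}
  v_p(\lambda(\zeta))\geq\sum_jr_jp^{j-N}=(N-N_0+1)\,p^{-N_0}.
\end{equation}
We choose $N$ so that this exceeds $s+2$. We also set $g:=1-z^{k/p}$, so that
$v_p(g(\zeta))=1/(p-1)$. The greatest common divisor of $\lambda$ and $1-z^k$
divides $g$. Therefore the annihilator of $1-z^k$ in $R/\lambda$ is killed by $g$
and maps to zero in $\OO/p^s$. Likewise, the annihilator of $\lambda$ in
$R/(1-z^k)$ is killed by $g$.

\begin{lem}\label{lem:free}
Let $\tau\in[kt_*,kt^*]\setminus\Sp$. Let $U'$ be a subrepresentation of $U$, or of
$U\oplus\LL^k$ if $\tau=kt^*$. Then $M^*_{U'}(X_\tau)$ is free of rank $D$ over
$R/\lambda_{U'}$, and it surjects on $M^*_{U''}(X_\tau)$ for all $U''\subset U'$.
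\end{lem}

\begin{proof}
Let $h\in S^1$ have order $p^j$, with $r':=\dim_\C U'^h>0$. The space $X_\tau^h$ is
a sublevel set at time $\tau/p^j\geq t_1$, so its rational cohomology has dimension
$D$. The Borel construction of $S(U'^h)$ has the rational cohomology of
$\CP^{r'-1}$. In the spectral sequence with this base and fiber $X_\tau^h$, the
differentials lower the fiber degree by odd numbers less than $2r'-2$. If $r'>1$,
then $2r'\leq\delta\tau/p^j$ by the choice of $N_0$. By
Proposition~\ref{prop:large}~(2), classes of opposite parity have degrees at least
$\delta\tau/p^j$ apart. So the spectral sequence degenerates. Summing over $h$, we
find that $M:=M^*_{U'}(X_\tau)$ has rank $Dd$ over $\Z_p$, where
$d:=\deg\lambda_{U'}$.

With coefficients modulo $p$, write $K^*(X_\tau;\F_p)$ as a sum of $b$ copies of
$\F_p[[z-1]]$ and of $b'$ cyclic modules of finite lengths $l_i\geq1$. By
\eqref{eq:gysin} for $\LL$, the number $b+2b'$ is the dimension of the ordinary mod
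$p$ $K$-theory, which is at most $\dim G(\tau;\F_p)=D$. As
$\lambda_{U'}\equiv\pm(z-1)^d$ modulo $p$,
\[
  Dd\leq\dim M^*_{U'}(X_\tau;\F_p)=bd+2\sum_i\min(l_i,d)\leq Dd.
\]
So $M$ has no $p$-torsion, $b+2b'=D$ and all $l_i\geq d$. By \eqref{eq:gysin}, $M/p$
is then free of rank $D$ over $\F_p[z]/(z-1)^d$. Nakayama's lemma and the rank count
show that $M$ is free.

If $U'=U''\oplus U'''$, the Thom isomorphism gives a long exact sequence relating
$M_{U'''}$, $M_{U'}$ and $M_{U''}$. These groups are torsion-free and their ranks
add up, so the connecting maps vanish.
\end{proof}

We set
\[
  V(\tau):=M^0_U(X_\tau)\otimes_R\OO/p^s.
\]
This module is free. Its rank is the dimension of the even part of $G(\tau)$, which
does not depend on $\tau$ by Proposition~\ref{prop:large}~(3). The operator $\gamma$
is bijective, because $M_U^0(X_\tau)/(z-1)$ is the ordinary $K$-theory, on which
$\psi^\ell$ is invertible.

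\subsection{Weights of the sublevel sets}
We follow the weights of $V(\tau)$ as $\tau$ decreases from $kt^*$ to $kt_*$. It is
convenient to say that a weight $j$ has \emph{degree} $2j-2nw_0$.

\begin{lem}\label{lem:start}
The module $V(kt^*)$ is admissible and has no weight of degree $0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:free}, $\Lambda:=M^0_{U\oplus\LL^k}(X_{kt^*})\otimes_R\OO$ is a
$\gamma$-module which lifts $V(kt^*)$ and is isomorphic to
$M^0_{\LL^k}(X_{kt^*})\otimes_R\OO$. By \eqref{eq:loc} and \eqref{eq:fixed}, it is
admissible, and the degrees of its weights are the even degrees of $G(t^*;\Q)$.
\end{proof}

\begin{lem}\label{lem:cross}
Let $\tau\in\Sp\cap(kt_*,kt^*)$. If $V(\tau^+)$ is admissible, so is $V(\tau^-)$.
The weights of $V(\tau^-)$ are obtained from those of $V(\tau^+)$ as follows: for
each good orbit $x^l$ of action $\tau/k$ with $\deg\hat x^l$ even, one weight of
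degree $\deg\hat x^l$ is replaced by a weight of degree $\deg\hat x^l-2$.
\end{lem}

\begin{proof}
Write $M_\pm:=M_U^0(X_{\tau^\pm})$, and let $f:M_+\to M_-$ be the restriction. Its
image is the kernel of the coboundary from $M_-$ to the sum of the groups $M^1_U$
of the cells. Consider the cell of an orbit $x^m$ of action $\tau$.

If $k\nmid m$, its groups $M^*_U$ are killed by $1-z^m$, which divides $g$ in $R$.
If $m=kl$, then $p\nmid l$ by the choice of $p$. Since $k$ is odd, $x^m$ and $x^l$
have indices of the same parity, and one is good if and only if the other is. By
the completion theorem and the Thom isomorphism at an odd prime, $K^*$ of the cell
vanishes if $x^m$ is bad. If $x^m$ is good, it is $R/(1-z^k)$, in the parity of
$\check x^m$. If this parity is even, then $M^1_U$ of the cell is killed by $g$, by
\eqref{eq:gysin}.

Let $Y$ be the wedge of the remaining cells, say $b$ in number. They correspond to
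the orbits $x^l$ of the statement, and $M^1_U(Y)=(R/(\lambda,1-z^k))^b$. If $M'$
denotes the kernel of the coboundary $\partial^*:M_-\to M^1_U(Y)$, we have shown
that
\begin{equation}\label{eq:image}
  gM'\subset\im f\subset M'.
\end{equation}
The map $\partial^*$ is onto. Indeed, by Nakayama's lemma and
Lemma~\ref{lem:free}, it is enough to check this in ordinary $K$-theory. The
cohomologies of $X_{\tau^-}$ and $Y$ have no $p$-torsion, so it is enough to check
it in cohomology modulo $p$. There it holds because $\tau$ is ascending.

Choose a basis of $M_-$ whose first $b$ vectors are mapped to the standard basis of
$M^1_U(Y)$ and whose other vectors are mapped to $0$. Then $M'$ is the image of a
diagonal matrix $\Delta$, and $\psi^\ell$ has a matrix $\Psi_-$, where
\[
  \Delta=\begin{bmatrix}(1-z^k)I_b&0\\0&I\end{bmatrix},\qquad
  \Psi_-=\begin{bmatrix}\alpha&(1-z^k)\beta\\ \beta'&\alpha'\end{bmatrix}.
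\]
Let $\sigma$ also denote the substitution $z\mapsto z^\ell$. We have
$\Psi_-\sigma(\Delta)=\Delta\Psi'$, with
\[
  \Psi':=\begin{bmatrix}\frac{1-z^{k\ell}}{1-z^k}\,\alpha&\beta\\[2pt]
  (1-z^{k\ell})\beta'&\alpha'\end{bmatrix}.
\]
Write $f=\Delta f'$, and let $\Psi_+$ be the matrix of $\psi^\ell$ on $M_+$. Since
$f$ is equivariant, $\Delta(f'\Psi_+-\Psi'\sigma(f'))=0$. The annihilator of $1-z^k$
vanishes in $\OO/p^s$, so $f'\Psi_+=\Psi'\sigma(f')$ over this ring. For the same
reason, \eqref{eq:image} shows that the cokernel of $f'$ over $\OO/p^s$ is killed by
$g(\zeta)$. Thus $f'$ is an isogeny from $V(\tau^+)$ to a module $V'$, and the
matrices of $V'$ and $V(\tau^-)$ are respectively
\[
  \begin{bmatrix}\ell\alpha&\beta\\0&\alpha'\end{bmatrix}\qquad\text{and}\qquad
  \begin{bmatrix}\alpha&0\\ \beta'&\alpha'\end{bmatrix}.
\]
By Lemma~\ref{lem:isog}, $V'$ is admissible with the weights of $V(\tau^+)$.

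The block $\alpha$ lifts to the $\gamma$-module
$K^1(Y)\otimes_R\OO=M^1_{\LL^k}(Y)\otimes_R\OO$. The fixed locus $Y^{C_k}$ is the
wedge of the cells of the orbits $x^l$ in length $w_0$. By \eqref{eq:loc}, $\alpha$
is admissible with weights of degrees $\deg\check x^l-1=\deg\hat x^l-2$. The weights
of $\ell\alpha$ then have degrees $\deg\hat x^l$. Choose block triangular lifts of
both matrices. The first exact sequence shows that $\alpha'$ is admissible and
carries the remaining weights of $V(\tau^+)$. The second gives the result.
\end{proof}

\begin{lem}\label{lem:end}
If $V(kt_*)$ is admissible, it has a weight of degree $0$.
\end{lem}

\begin{proof}
Let $X:=X_{kt_*}$, $M:=M_U^0(X)$, $M_k:=M^0_{\LL^k}(X)$, and let $j_0:=nw_0$. Let
$\Lambda$ be a $\gamma$-module lifting the free $\OO/\lambda(\zeta)$-module
$M\otimes_R\OO$. It is admissible with the weights of $V(kt_*)$.

Consider $P:=K^0(X\wedge S(U)_+\wedge S(\LL^k)_+)$. The two Gysin sequences embed
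$M/(1-z^k)$ and $M_k/\lambda$ in $P$, compatibly with $\psi^\ell$. The cokernel of
the first embedding is the kernel of $1-z^k$ on the free $R/\lambda$-module
$M^1_U(X)$, so it is killed by $g$. Hence
\[
  g^2(M_k/\lambda)\subset gM/(1-z^k)M.
\]
Since $g\,\Phi_k=1-z^k$, the right hand side is a quotient of $g(\zeta)\Lambda$.

On the other hand, $G(t_*)$ is one-dimensional of degree $0$. By \eqref{eq:loc},
$M_k$ surjects on a non-zero fractional ideal $L\subset\KK$, with
$\gamma=\ell^{j_0}\sigma$. So $g(\zeta)^2L/\lambda(\zeta)L$ is isomorphic to
$\Lambda_1/\Lambda_2$ for some invariant lattices
$\Lambda_2\subset\Lambda_1\subset\Lambda$. These lattices are admissible with the
weights of $\Lambda$. The smallest power of $p$ which lies in $g(\zeta)^2L$ defines
an element of this quotient. It is killed by $\gamma-\ell^{j_0}$, and its order is
at least $p^s$ by the choice of $N$. If $j_0$ were not a weight,
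Lemma~\ref{lem:sen}~(1) applied to $\Lambda_2$ would bound this order by $p^C<p^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
By Lemmas~\ref{lem:start} and~\ref{lem:cross}, all the $V(\tau)$ are admissible.
The multiplicity of the weight of degree $0$ vanishes at $\tau=kt^*$. As $\tau$
decreases, it goes up by one for each good orbit $x^l$ of action in $(t_*,t^*)$
with $\deg\hat x^l=2$, that is, of index $n+1$. It goes down by one for each such
orbit of index $n-1$. So it equals $m_{n+1}-m_{n-1}$ at $\tau=kt_*$, and this number
is positive by Lemma~\ref{lem:end}.
\end{proof}

The absence of resonant pairs allowed $r_j$ to be proportional to $\tau/p^j$ in
Lemma~\ref{lem:free}. Each subgroup $C_{p^j}$ then contributes the same amount to
\eqref{eq:val}, and the sum diverges with $N$. With a resonant pair, classes of
opposite parity stay at bounded distance. The $r_j$ would have to be bounded, and so
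would the valuation of $\lambda(\zeta)$. We do not know how to treat that case.

\end{document}
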